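\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Jc{{\mathcal J}}
\newcommand\Pc{{\mathcal P}}
\newcommand\Qc{{\mathcal Q}}
\newcommand\Dc{{\mathcal D}}
\newcommand\Ec{{\mathcal E}}
\newcommand\Uc{{\mathcal U}}
\newcommand\Ps{{\mathbb P}}
\newcommand\FF{{\mathbb F}}
\newcommand\ZZ{{\mathbb Z}}
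\newcommand\Ga{{\mathbb G}_a}
\newcommand\kb{{\bar k}}
\newcommand\St{{\widetilde S}}

\begin{document}
\title[DEL PEZZO SURFACES OVER FINITE FIELDS]{UNIRATIONALITY OF DEL PEZZO
SURFACES OF DEGREE ONE OVER FINITE FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a del Pezzo surface of degree one over a finite field $\FF_q$. We
prove that $S$ is unirational over $\FF_q$ whenever $q$ is odd and larger than
an absolute constant. It follows that, for all but finitely many primes $p$,
every del Pezzo surface over every finite field of characteristic $p$ is
unirational. For even $q$ we prove unirationality with no bound on $q$,
provided that $S$ has an ordinary anticanonical curve. In Picard rank one,
unirationality was known only for the special surfaces constructed by Cheltsov,
Loginov, Orlov and Prokhorov. Our main tool is the relative Jacobian of a
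Halphen fibration, which turns isogenies of anticanonical curves into dominant
maps of del Pezzo surfaces.
\end{abstract}
\maketitle

\section{Del Pezzo surfaces and Jacobians of Halphen fibrations}
\subsection{Introduction}

A del Pezzo surface with a rational point is expected to be unirational over
its field of definition. Over a finite field there is always a rational point,
and the expectation has been confirmed in every degree $d\ge2$ (\cite{Ma},
\cite{Ko2}, \cite{Kn}, \cite{STV}, \cite{FvL}).

Much less is known in degree one. Koll\'ar and Mella \cite{KM} settled the case
of Picard rank at least two in characteristic different from $2$. The first
unirational examples of Picard rank one, including one over $\FF_5$, were found
very recently by Cheltsov, Loginov, Orlov and Prokhorov \cite{CLOP}. Their
construction starts from a del Pezzo surface of higher degree, and this
restricts the Galois action. For instance, it never gives a surface for which
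Frobenius has irreducible characteristic polynomial on the lattice $E_8$ (see
\cite{CLOP}, \S3).

In this paper we prove that \emph{there is a constant $q_0$ such that every del
Pezzo surface of degree one over $\FF_q$ is unirational if $q$ is odd and
$q\ge q_0$} (Theorem \ref{th:main}). The constant does not depend on the
characteristic, so prime fields are included. The problem is thereby solved
for all finite fields in all but finitely many characteristics. For even $q$ no
bound is needed, but we have to assume that some anticanonical curve is
ordinary (Theorem \ref{th:two}).

Two cases are left open. The first consists of the finitely many surfaces over
fields of odd order less than $q_0$, a constant which we do not compute. The
second consists of the surfaces in characteristic $2$ whose smooth
anticanonical curves are all supersingular. We do not claim that our
parametrizations are separable.

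In the first part we blow up a torsion point of an anticanonical curve. This
gives a genus one fibration with a multiple fibre, and we determine the dual
fibration, which parametrizes line bundles of degree zero on its fibres (Theorem
\ref{th:jac}). As a result, an isogeny of anticanonical curves with constant
cyclic kernel induces a dominant map of del Pezzo surfaces. Jacobians of such
fibrations were identified by Rains \cite{Ra}; we give a proof because we need
the result over nonclosed fields and for $p$-torsion points of cuspidal curves.
The use of the Abel--Jacobi map to transfer unirationality comes from \cite{DG}
and \cite{CLOP}.

The second part produces families of rational curves in characteristic $p$. A
surface with a cuspidal anticanonical curve is the Jacobian of a family of
fibrations parametrized by the additive group, and each of them has a rational
multisection. If $j$ is not constant, the images of these multisections sweep
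out the surface (Theorem \ref{th:cusp}). This is the strategy that Zou
\cite{Zo} has recently applied to supersingular K3 surfaces and their
Artin--Tate twists.

The third part reduces the general case to the cuspidal one. Isogenies define
correspondences on the moduli space of marked surfaces. We show that their
iterates join any given surface to the cuspidal locus, through a geometrically
irreducible variety of chains (Theorem \ref{th:chain}). This part is also valid
in characteristic zero, which is why the final bound is uniform in $p$.

\subsection{Preliminaries}\label{ss:prelim}

The fields denoted by $k$ and $K$ are perfect, and varieties are geometrically
integral. We say that $S'$ \emph{dominates} $S$ over $K$ if there is a dominant
rational map $S'\dashrightarrow S$ defined over $K$. A variety is
\emph{unirational} if it is dominated by a projective space over the ground
field.

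Let $S$ be a del Pezzo surface of degree one. We recall some standard facts
(\cite{De}, \cite{SS}). The system $|-K_S|$ is a pencil of geometrically
integral curves with one base point $o$. Blowing up $o$ gives an elliptic
surface $\St\to\Ps^1$ with Weierstrass equation
\begin{equation}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6\,,
\label{eq:w}
\end{equation}
where $a_i$ is a binary form of degree $i$. We write $s$ for an affine
coordinate on the base. Conversely, contracting the zero section of a
geometrically rational elliptic surface with geometrically integral fibres gives
a del Pezzo surface of degree one.

Over an algebraically closed field, $K_S^\perp\subset\Pic(S)$ is isometric to
the negative definite lattice $\Lambda$ of type $E_8$. Restriction to the
generic fibre identifies $K_S^\perp$ with the Mordell--Weil group of $\St$. In
particular, this group is torsion-free.

We call $S$ \emph{isotrivial} if the $j$-invariant of the pencil is constant. In
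that case $j=0$. Indeed, for any other constant the generic fibre would be a
twist of a constant curve by a cyclic group of order dividing $4$. Such a group
fixes a point of order two, which would give a torsion section. If $S$ is not
isotrivial, then $j\colon\Ps^1\to\Ps^1$ has degree at most $12$, and there is a
geometric fibre of type $I_1$.

Over every algebraically closed field there are non-isotrivial surfaces with a
cuspidal anticanonical curve. To get one, take the pencil spanned by a cuspidal
plane cubic and a general cubic, and blow up eight of its nine base points. All
members of this pencil are integral, because the other cubics have codimension
two, and one member has $j\ne0$.

\subsection{Periods}

Let us fix a continuous action of $\Gal(\kb/k)$ on $\Lambda$ by isometries. It
induces an action of $\Gal(\bar K/K)$ for every $K\supseteq k$. A \emph{marked
surface} over $K$ is a del Pezzo surface $S$ of degree one over $K$ together
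with an equivariant isometry $\Lambda\simeq K_S^\perp\subset\Pic(S_{\bar K})$.
Every surface over $k$ can be marked, for a suitable choice of the action.

\begin{defin}
A \emph{period datum} over $K$ is a pair $(G,\phi)$, where $G$ is an elliptic
curve over $K$ or the group $\Ga$, and $\phi\colon\Lambda\to G(\bar K)$ is an
equivariant homomorphism such that $\phi(\alpha)\neq0$ for every root $\alpha$.
\end{defin}

Let $S$ be a marked surface and $C$ a smooth or cuspidal anticanonical curve
defined over $K$. The smooth locus $G$ of $C$, with origin $o$, is identified
with $\Pic^0(C)$, and we put $\phi(\alpha)=\Oc_S(\alpha)_{\vert C}$. If $\alpha$
is a root, then $\phi(\alpha)$ is the point where $C$ meets the exceptional
curve of class $\alpha-K_S$. Exceptional curves do not pass through $o$, so
$(G,\phi)$ is a period datum. The following Torelli theorem is classical
(cf.~\cite{Lo}, \cite{FMW}).

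\begin{prop}
The rule $(S,C)\mapsto(G,\phi)$ is an equivalence between the groupoid of marked
surfaces over $K$ with a smooth or cuspidal anticanonical curve and the groupoid
of period data over $K$.
\label{p:torelli}
\end{prop}
\begin{proof}
By Galois descent we may assume that $K$ is algebraically closed. Write
$\Lambda=\kappa^\perp$ in the lattice $\ZZ^{1,8}$ with standard basis
$h,e_1,\dots,e_8$, where $\kappa=-3h+\sum e_i$. Given $(G,\phi)$, let $C$ be the
Weierstrass curve with smooth locus $G$. Embed $C$ in $\Ps^2$ by
$\Oc_C(3o)\otimes\phi(h+3\kappa)$ and blow up the points $\phi(e_i+\kappa)$.
These points are distinct, because $e_i-e_j$ is a root.

On the resulting surface $C$ is anticanonical, $C^2=1$, and its period
homomorphism is $\phi$. A curve disjoint from $C$ would be a $(-2)$-curve, whose
class would be a root in the kernel of $\phi$. Hence $C$ is ample. Conversely,
on a marked surface the $e_i$ are the classes of eight disjoint exceptional
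curves, and contracting them reverses the construction. Both constructions are
functorial.
\end{proof}

The same constructions work for families over an arbitrary base.

\subsection{The Jacobian of a Halphen fibration}

Let $(G',\phi')$ be a period datum over $K$ and let $P\in G'(K)$ have finite
order $m>1$. Let $\psi\colon G'\to G=G'/\langle P\rangle$ be the quotient, and
assume that $(G,\psi\phi')$ is again a period datum. We denote by $(S',C')$ and
$(S,C)$ the corresponding pairs. Let $X$ be the blow-up of $S'$ at $P$, let
$R\simeq\Ps^1_K$ be the exceptional curve, and let $D$ be the strict transform
of $C'$.

\begin{thm}
The system $|mD|$ defines a relatively minimal genus one fibration
$\pi\colon X\to\Ps^1$ with smooth generic fibre $X_\eta$. Its fibres other than
$mD$ are geometrically integral, and its Jacobian fibration is isomorphic to
$\St\to\Ps^1$, with $C$ corresponding to $mD$. In particular, the Abel--Jacobi
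map
$$
f\colon X\dashrightarrow\St\,,\qquad x\mapsto\Oc_{X_\eta}(mx-R)\,,
$$
shows that $S'$ dominates $S$ over $K$.
\label{th:jac}
\end{thm}
\begin{proof}
1. \emph{The fibration.} We have $K_X=-D$, and $N=\Oc_D(D)=\Oc_D(o-P)$ has order
$m$. Thus $N^{\pm i}$ has no cohomology for $0<i<m$. The sequences
$$
0\to\Oc_X((i-1)D)\to\Oc_X(iD)\to N^i\to0
$$
show that $|mD|$ is a pencil without base points. We let $mD$ be the fibre over
$\infty$. The filtration of $\Oc_{mD}$ with quotients $N^{-i}$, $0\le i<m$,
gives $h^0(\Oc_{mD})=1$ and $\Pic^0(mD)=\Pic^0(D)=G'$.

Over $\bar K$ we have $K_X^\perp=\Lambda\oplus\ZZ D$. A component of another
fibre has a class $\alpha+nD$, with $\alpha^2\in\{0,-2\}$ by adjunction. Since
it is disjoint from $D$, we get $\phi'(\alpha)=nP$. By our assumption $\alpha$
is not a root. Hence $\alpha=0$ and $m$ divides $n$, so the component is the
whole fibre.

It follows that $\pi$ is relatively minimal and cohomologically flat, and that
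$R^1\pi_\ast\Oc_X$ is invertible. Its degree is $-1$ because $\chi(\Oc_X)=1$. By
Tsen's theorem, the group of $\bar K(s)$-points of the Jacobian of $X_\eta$ is
$K_X^\perp/\ZZ D=\Lambda$. This group would be torsion for a quasi-elliptic
fibration, so $X_\eta$ is smooth.

2. \emph{The Jacobian surface.} Let $J\to\Ps^1$ be the relatively minimal model
of the Jacobian, and $\Jc$ its N\'eron model. We use Theorem 3.1 of \cite{LLR}.
For a regular model of a smooth projective curve over a discrete valuation ring
with perfect residue field, it says that the canonical map from $H^1(\Oc)$ to
the Lie algebra of the N\'eron model of the Jacobian has kernel and cokernel of
the same length. Since $R^1\pi_\ast\Oc_X$ is torsion-free, we obtain
\begin{equation}
\Oc_{\Ps^1}(-1)\simeq R^1\pi_\ast\Oc_X\xrightarrow{\ \sim\ }\Lie(\Jc)\,.
\label{eq:lie}
\end{equation}
Therefore $J$ is geometrically rational. Its geometric Mordell--Weil rank is
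$8$, so its geometric fibres are integral by the Shioda--Tate formula. Thus
$J=\St_1$ for a del Pezzo surface $S_1$ over $K$, and we have an equivariant
isomorphism of groups $\theta\colon\Lambda\to K_{S_1}^\perp$.

3. \emph{The map $\theta$ is an isometry.} Work over $\bar K$. Choose a cover
$B\to\Ps^1$, of degree $d$ say, over which $X$ acquires a section. Let $Y\to B$
be a smooth projective model of the common generic fibre of $X_B$ and $J_B$ which
maps to both $X$ and $J$. The pull-backs to $Y$ of $\alpha$ and $\theta\alpha$
are orthogonal to every vertical curve, and they differ by a vertical divisor.
Hence they have the same square, that is, $d\,\alpha^2=d\,(\theta\alpha)^2$.

4. \emph{The periods.} By cohomological flatness, $\Pic^0_{X/\Ps^1}$ is a smooth
algebraic space (\cite{BLR}, 8.3 and 8.4). The N\'eron property gives a
homomorphism $\Pic^0_{X/\Ps^1}\to\Jc$, which is \'etale by (\ref{eq:lie}). Over
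$\infty$ it induces an \'etale isogeny $\psi_1\colon G'\to\Jc_\infty$. By
construction, the period datum of $S_1$, with the marking $\theta$ and the fibre
over $\infty$, is $(\Jc_\infty,\psi_1\phi')$.

The line bundle $\Oc_X(D)$ is trivial on $X_\eta$, so $\psi_1(P)=0$. Conversely,
by \'etaleness any point of $\ker\psi_1$ extends, over the strict henselization
at $\infty$, to a line bundle which is trivial on the generic fibre. Such a line
bundle is a power of $\Oc_X(D)$. Hence $\ker\psi_1=\langle P\rangle$, and
Proposition \ref{p:torelli} gives $S_1\simeq S$.

Finally, $R$ has degree $m$ over $\Ps^1$. On the geometric generic fibre $f$ is
multiplication by $m$ up to translation, so it is dominant.
\end{proof}

Away from $\infty$ the fibration $\pi$ has sections locally for the \'etale
topology, so it is locally isomorphic to $\St$ there.

\section{Families of rational curves in positive characteristic}

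In this section $k$ has characteristic $p>0$. We shall use the following
observation twice. Let $K$ be the perfect closure of a rational function field
$k(h)$, and suppose that a rational map $\Ps^1_K\dashrightarrow S_K$ has dominant
composition with the projection $S_K\to S$. Then $k(S)$ embeds in
$k(h^{1/p^n},t)$ for some $n$, so $S$ is unirational over $k$. If the
composition is not dominant, then the image of $\Ps^1_K$ lies in a curve defined
over $k$.

\subsection{Surfaces with a cuspidal anticanonical curve}

Let $S$ be a non-isotrivial marked surface over $k$ with a cuspidal
anticanonical curve defined over $k$. Let $(\Ga,\phi)$ be its period datum.

We denote by $V$ the twist of $\Hom(\Lambda,\Ga)$ by the Galois action on
$\Lambda$. It is a vector group of dimension $8$ over $k$, and $\phi\in V(k)$.
Composition with $\wp(x)=x^p-x$ is an \'etale isogeny $V\to V$. Therefore
$$
H=\{(u,c)\in V\times\Ga \mid \wp\circ u=c\,\phi\}
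$$is a smooth unipotent group of dimension one, finite over the $c$-line. Since
$k$ is perfect, its identity component $H^0$ is isomorphic to $\Ga$.

Let $K$ be the perfect closure of $k(H^0)$ and let $(u,c)\in H(K)$ be the
generic point of $H^0$. We apply Theorem \ref{th:jac} to the period datum
$(\Ga,u)$ and the point $P=1$, which has order $p$. The quotient datum
$(\Ga,c\,\phi)$ is isomorphic to $(\Ga,\phi)$. So we obtain a fibration
$X\to\Ps^1$ over $K$ whose Jacobian is the \emph{constant} surface $\St_K$.

We now extend scalars to $\Omega=\bar K$. Put $F=\Omega(s)$ and let $E$ be the
generic fibre of $\St_\Omega$, an ordinary elliptic curve defined over $\kb(s)$.
The generic point $r$ of $R$ is a closed point of degree $p$ of the $E$-torsor
$X_\eta$. We write $L$ for its residue field.

\begin{lemma}
The conjugates $X^\gamma$, for $\gamma\in\Aut(\Omega/\kb)$, fall into infinitely
many isomorphism classes over $\Omega$. The same is true of their generic fibres
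over $F$.
\label{l:move}
\end{lemma}
\begin{proof}
The curve $D$ is the only member of $|-K_X|$, and there is a unique isomorphism
$\Pic^0(D)\simeq\Ga$ which takes $\Oc_D(D)$ to $-1$. The image of the
restriction map $K_X^\perp\to\Pic^0(D)=\Omega$ is therefore an invariant of $X$.
It is the finite group $u(\Lambda)+\FF_p$. Since $c$ is transcendental over
$\kb$, so is some element of this group, which thus has infinitely many
conjugates. The second assertion follows from the uniqueness of relatively
minimal models.
\end{proof}

\begin{lemma}
The extension $L/F$ is separable.
\label{l:sep}
\end{lemma}
\begin{proof}
Otherwise $L=\Omega(z)$ with $z^p=s$. Over $L$ the subscheme $r\subset X_\eta$
becomes $p$ times a point, which is an orbit of the Frobenius kernel
$E_1\subset E$. Hence $r$ is an $E_1$-torsor and $X_\eta$ is the induced
$E$-torsor.

Choose a nonzero invariant vector field $v$ on $E$ defined over $\kb(s)$. Then
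$v^p=Av$, where $A\in\kb(s)$ is nonzero because $E$ is ordinary. The action of
$E_1$ on $r$ is determined by the derivation $\delta=w\,\partial_z$ that $v$
induces on $L$. Here $w\in L^\times$ and $\delta^p=A\delta$.

Let $U$ be a dense open subset of the affine $s$-line, defined over $\kb$, over
which $\St$ is smooth and $v$ generates the Lie algebra. Over $U_\Omega$ the
field $v$ is regular and nowhere zero on $X$, and it is tangent to the smooth
curve $R$. Thus $w$ has no zeros or poles over $U_\Omega$. It follows that
$w=\lambda w_0$ with $\lambda\in\Omega^\times$ and $w_0\in\kb(z)$. The equation
$$
\lambda^{p-1}(w_0\partial_z)^p=A\,w_0\partial_z\neq0
$$
shows that $\lambda\in\kb$. Then $\delta$, and with it $X_\eta$, is defined over
$\kb(s)$. This contradicts Lemma \ref{l:move}.
\end{proof}

\begin{thm}
Let $k$ be a perfect field of positive characteristic. A non-isotrivial del
Pezzo surface of degree one over $k$ with a cuspidal anticanonical curve defined
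over $k$ is unirational over $k$.
\label{th:cusp}
\end{thm}
\begin{proof}
It is enough to prove that the curve $f(R)\subset\St_\Omega$ is not defined over
$\kb$. Suppose that it is, so that the closed point $y=f(r)$ of $E$ is fixed by
$\Aut(\Omega/\kb)$.

At a fibre of type $I_1$, the curve $E$ is a Tate curve whose parameter is a
uniformizer. Its points of order $p$ generate the inseparable extension given by
the $p$-th root of that parameter. Hence $E[p](F^{\rm sep})=0$, and $f$ is
injective on $X_\eta(F^{\rm sep})$. By Lemma \ref{l:sep}, $f$ maps $r$
isomorphically onto $y$.

Consequently every $X_\eta^\gamma$ has an $L$-point lying over the tautological
point $y\in E(L)$. Taking it as the origin identifies the pair
$(X_\eta^\gamma,f^\gamma)$ over $L$ with the trivial torsor and the map
$x\mapsto px+y$. So all these pairs are isomorphic over $F^{\rm sep}$. The
isomorphisms are unique, because the automorphism group of such a pair is
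$E[p](F^{\rm sep})$. Therefore they descend to $F$, against Lemma \ref{l:move}.
\end{proof}

\subsection{Characteristic two}

When $p=2$ we have $j=a_1^{12}/\Delta$ in Eq.~(\ref{eq:w}). So $S$ is
non-isotrivial exactly when $a_1\neq0$, that is, when $S_\kb$ has an ordinary
anticanonical curve. In this case no cusp is needed, because the points of order
two form a rational curve.

We shall multiply a multisection along the fibres, as in \cite{BT}. Torsion
points on del Pezzo surfaces of degree one were studied for the sake of density
in \cite{SvL}, and bisections coming from ramification points are used in degree
two in \cite{U}.

\begin{thm}
Every non-isotrivial del Pezzo surface of degree one over a perfect field of
characteristic $2$ is unirational.
\label{th:two}
\end{thm}
\begin{proof}
The function $a_1x+a_3$ cuts out on the generic fibre of $\St$ a divisor of
degree two, supported at the point of order two. Since there are no torsion
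sections, this divisor is a reduced, purely inseparable point of degree two. Its
closure $T\subset S$ has function field $k(\sqrt s)$, and $a_1x+a_3$ vanishes to
order one along $T$.

Let $K$ be the perfect closure of $k(T)$ and $P\in S(K)$ the generic point of
$T$. It has order two on the smooth anticanonical curve through it, whose period
homomorphism is injective. So Theorem \ref{th:jac} applies to the blow-up $X$ of
$S_K$ at $P$. We write $J$ for its Jacobian.

The involution $\beta\colon y\mapsto y+a_1x+a_3$ fixes $P$. Since
$d(a_1x+a_3)\ne0$ at $P$, it acts on the tangent space by a nontrivial unipotent
map, and hence nontrivially on $R$. It preserves each fibre of $\pi$, because it
acts trivially on $|-2K_S|$. Thus $R\to\Ps^1$ is the quotient by $\beta$. In
characteristic $2$ such a cover has only one branch point, which must be
$\infty$.

The fibre of $J$ over $\infty$ is smooth. Hence $J\times_{\Ps^1}R$ is a smooth
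elliptic surface with integral fibres and $\chi=2$. By the height formula
\cite{SS} it has no nonzero torsion section. Therefore the points
$$
r_n=r+n(r-\beta r)\in X_\eta(K(R))\,,\qquad n\in\ZZ\,,
$$
are distinct. They define infinitely many rational curves $\Gamma_n\subset X$
over $K$. As $\pi$ has no section, $\Gamma_n\cdot D=1$.

Suppose that $\Gamma_n$ is the strict transform of a curve $Z\ne T$ defined over
$\kb$. Then $P\notin Z$, so $-K_S\cdot Z=1$. By the Hodge index theorem the
rational curve $Z$ is an exceptional curve or a singular anticanonical curve.
There are only finitely many of these. Hence for some $n$ the map $R\to S$
defined by $r_n$ is dominant.
\end{proof}

\begin{remark}
The surface
$$
y^2+(u+v)xy=x^3+uvx^2+u^3(u+v)x+uv(u^2+uv+v^2)^2
$$
over $\FF_2$ is used in (\cite{CLOP}, \S3) to show the limits of the
construction given there. By Theorem \ref{th:two} it is unirational over
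$\FF_2$.
\end{remark}

\section{Isogeny correspondences and unirationality over finite fields}

In this section $k$ is a perfect field of characteristic $p\neq2$, and
\emph{$p=0$ is allowed}. The letter $m$ denotes a prime different from $p$.

\subsection{The correspondences}

Marked surfaces have no automorphisms, and they have a fine moduli space $M$,
smooth of dimension $8$ over $k$. Over $\kb$ it is the space of ordered
$8$-tuples of points of $\Ps^2$ in general position, modulo projectivities. The
$k$-structure is obtained by twisting with the Galois action on $\Lambda$.

Let $\Pc\to M$ be the variety of marked surfaces with a smooth anticanonical
curve. It is open in a $\Ps^1$-bundle, and it parametrizes the period data
$(E,\phi)$ with $E$ elliptic. Let $Z_m$ parametrize the triples $(E',P,\phi')$
where $P\in E'$ has order $m$ and $(E'/\langle P\rangle,\psi\phi')$ is a period
datum. There are two morphisms
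$$
\sigma,\tau\colon Z_m\to M\,,
$$
which send a triple to the surfaces $S'$ and $S$ of Theorem \ref{th:jac},
respectively. \emph{For every $z\in Z_m(K)$, the surface $\sigma(z)$ dominates
$\tau(z)$ over $K$.}

Both morphisms factor through $\Pc$. For $\sigma$, the map $Z_m\to\Pc$ forgets
$P$ and is \'etale. For $\tau$ it is finite \'etale. Indeed, by Cartier duality,
to give $(E',P,\psi)$ over a curve $E$ is to give an embedding
$\mu_m\hookrightarrow E$, with $E'=E/\mu_m$. The liftings $\phi'$ of $\phi$ then
form a torsor under $\Hom(\Lambda,\langle P\rangle)$. Thus $\sigma$ and $\tau$
are smooth of relative dimension one.

\begin{lemma}
Let $S$ be a marked surface over an algebraically closed field $\Omega$. Assume
that $m=2$, or that $m\ge13$ and $S$ is not isotrivial. Then $\sigma^{-1}(S)$
and $\tau^{-1}(S)$ are irreducible curves.
\label{l:irr}
\end{lemma}
\begin{proof}
Let $E$ be the generic fibre of $\St$ over $F=\Omega(s)$, so that its period
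homomorphism is an isomorphism $\phi\colon\Lambda\to E(F)$. In particular, both
fibres are nonempty. We have to show that the Galois group of $F$ is transitive
on the points of order $m$ of $E$, and on the pairs formed by an embedding
$\mu_m\hookrightarrow E$ and a lifting of $\phi$.

Let $m=2$. As $E(F)$ is torsion-free, a point $(x_0,0)$ of order two generates a
cubic extension $L$ of $F$. The liftings of $(x,y)\in E(F)$ are defined over
$L(\sqrt{x-x_0})$. The descent map $E(F)/2E(F)\to L^\times/L^{\times2}$,
$(x,y)\mapsto x-x_0$, is injective (\cite{Ca}, \S15). So the $2^8$ liftings of
$\phi$ are conjugate over $L$.

Now let $m\ge13$. By Igusa's theorem \cite{Ig}, the Galois group of $\Omega(j)$
acts on the $m$-torsion of the generic elliptic curve, modulo $\pm1$, through
the whole of $\PSL_2(\FF_m)$. This simple group has no proper subgroup of index
at most $12$, and $[F:\Omega(j)]\le12$. Hence the Galois group of $F_m=F(E[m])$
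over $F$ maps onto $\PSL_2(\FF_m)$, so it is $\SL_2(\FF_m)$. This proves the
assertion on $\sigma$.

For $\tau$ we use the standard argument of Kummer theory (cf.~\cite{Ri}). The
image of $\Gal(F^{\rm sep}/F_m)\to\Hom(\Lambda,E[m])$ is an
$\SL_2(\FF_m)$-submodule. Since $E[m]$ is absolutely irreducible, a proper
submodule vanishes on some $\alpha\in\Lambda\setminus m\Lambda$. The point
$\phi(\alpha)$ would then be divisible by $m$ in $E(F_m)$. The central element
$-1$ forces $H^1(\SL_2(\FF_m),E[m])=0$, so $\phi(\alpha)$ would be divisible by
$m$ in $E(F)$, which is false.

Hence all the homomorphisms $\phi''\colon\Lambda\to E(F^{\rm sep})$ with
$m\phi''=\phi$ are conjugate over $F_m$. Every lifting of $\phi$ to $E/\mu_m$ is
the image of one of them, and the assertion on $\tau$ follows.
\end{proof}

The next lemma will allow us to leave the isotrivial locus.

\begin{lemma}
Let $m=2$ and let $S$ be an isotrivial marked surface over $\kb$. Then $\tau(z)$
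is not isotrivial for general $z\in\sigma^{-1}(S)$.
\label{l:escape}
\end{lemma}
\begin{proof}
Write $S$ as $y^2=\Phi(x,s)$. Let $P=(x_0,0)$ be the geometric generic point of
the curve $\Phi=0$. It lies over a point $s_0$, and we put $\epsilon=s-s_0$. Let
$x=x_0+x_1\epsilon$ be the tangent line to this curve at $P$. The Halphen pencil
consists of the members of $|-2K_S|$ which are singular at $P$, namely
$x=x_0+x_1\epsilon+t\epsilon^2$. So its generic member is birational to
$$
y^2=\epsilon^{-2}\,\Phi(x_0+x_1\epsilon+t\epsilon^2,\,s_0+\epsilon)
=g_0+g_1\epsilon+\dots+g_4\epsilon^4\,.
$$
The Jacobian has $j=0$ if and only if $I=12g_0g_4-3g_1g_3+g_2^2$ is zero. We
must show that $I$ is a nonzero polynomial in $t$.

If $p\ne3$, then $\Phi=x^3+b$, where the binary sextic $b$ has no multiple root
because $S$ is smooth. We have $x_0\neq0$. Completing the square in the binary
form $x_0+x_1\epsilon+t\epsilon^2$, we may change homogeneous coordinates and
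shift $t$ so that $x_0=1$ and $x_1=0$. Then
$b=-1+c_2\epsilon^2+\dots+c_6\epsilon^6$, and
\begin{align*}
I&=12(c_2+3t)(c_6+t^3)-3c_3c_5+(c_4+3t^2)^2\\
&=45t^4+12c_2t^3+6c_4t^2+36c_6t+12c_2c_6-3c_3c_5+c_4^2\,.
\end{align*}
This vanishes only if $p=5$ and $c_2=c_4=c_6=c_3c_5=0$. But then
$b=-1+c_3\epsilon^3$ or $b=-1+c_5\epsilon^5$, and both sextics have a multiple
root in characteristic $5$.

If $p=3$, then $\Phi=x^3+ax+b$. Write $a=\sum a_{(i)}\epsilon^i$ and
$b=\sum b_{(i)}\epsilon^i$, with coefficients in $\kb[s_0]$. We have $I=g_2^2$,
where
$$
g_2=a_{(2)}t+a_{(3)}x_1+a_{(4)}x_0+b_{(4)}\,,\qquad
x_1=-\frac{a_{(1)}x_0+b_{(1)}}{a_{(0)}}\,.
$$
Suppose that $I=0$. Since $x_0\notin\kb(s_0)$, we get
$$
a_{(2)}=0\,,\qquad a_{(0)}a_{(4)}=a_{(1)}a_{(3)}\,,\qquad
a_{(0)}b_{(4)}=a_{(3)}b_{(1)}\,.
$$
By the first two equations, $a$ is a linear form times the cube of a linear
form. Our supposition does not depend on the coordinate $s$, so we may put the
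triple root at infinity. Then $\deg a\le1$, and the third equation gives
$b_{(4)}=0$. If $b=\sum\beta_is^i$, then $b_{(4)}=\beta_4+2\beta_5s_0$, so
$\beta_5=0$. But now $S$ is singular at the point $y=0$, $x^3=-\beta_6$ of the
fibre at infinity, which is absurd.
\end{proof}

\subsection{Chains of isogenies}

From now on we fix a marked surface $S$ over $k$.

\begin{defin}
A \emph{family of covers} of $S$ is a $k$-variety $T$ with a morphism
$e\colon T\to M$ such that, for every $K\supseteq k$ and $t\in T(K)$, the
surface $e(t)$ dominates $S_K$ over $K$.
\end{defin}

The point $\Spec k\to M$ defined by $S$ is such a family. Given $(T,e)$, we put
$T[m]=T\times_{M,\tau}Z_m$ and map it to $M$ by $\sigma$. Suppose that the
geometric generic member of $T$ satisfies the hypothesis of Lemma \ref{l:irr}.
Then $T[m]\to T$ is smooth with geometrically irreducible generic fibre, so
$T[m]$ is again a family of covers.

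Let $Y,Y'\subseteq M_\kb$ be the closures of the images of $T$ and $T[m]$. Then
$\tau^{-1}(Y)\subseteq\sigma^{-1}(Y')$, so $\dim Y'\ge\dim Y$. If the dimensions
are equal and Lemma \ref{l:irr} also applies to the generic member of $Y'$, then
by irreducibility
\begin{equation}
\tau^{-1}(Y)=\sigma^{-1}(Y')\,.
\label{eq:stall}
\end{equation}

For an elliptic curve $E$ over an algebraically closed field $\Omega\supseteq k$,
we write $A_E=\Hom(\Lambda,E)\simeq E^8$. Proposition \ref{p:torelli} gives a
rational map
$$
\nu_E\colon A_E\dashrightarrow M_\Omega\,,
$$
which we regard as a morphism on the open set of period data. If $j(E)\neq0$,
the surfaces in its image are not isotrivial. Each of them has only finitely
many anticanonical curves isomorphic to $E$. Hence $\nu_E$ is quasi-finite, and
therefore dominant.

\begin{lemma}
Let $B$ be a proper closed subset of $A_E$. If $m$ is large enough, $B$ contains
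no translate of $\Hom(\Lambda,C)$ for any subgroup $C\subset E$ of order $m$.
\label{l:dense}
\end{lemma}
\begin{proof}
Under the product of the maps $x\colon E\to\Ps^1$, the set $B$ goes into a
hypersurface of $(\Ps^1)^8$, of degree at most $d$ in each variable, say. This
hypersurface contains no product of eight sets with more than $d$ elements each.
So it suffices to take $m>2d$.
\end{proof}

\begin{prop}
There is a family of covers of $S$ for which $e$ is dominant.
\label{p:dom}
\end{prop}
\begin{proof}
Start from $\Spec k$ and repeat the operation $T\mapsto T[2]$. The dimension of
the image cannot grow indefinitely, so Eq.~(\ref{eq:stall}) holds at some step.
By Lemma \ref{l:escape}, one of the two sets $Y$ and $Y'$ then contains a
non-isotrivial surface. So there is a family $T$ whose generic member is not
isotrivial.

For such a family and $m\ge13$, the generic member of $T[m]$ is not isotrivial
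either, since it contains an anticanonical curve with transcendental
$j$-invariant. It is enough to prove that if $Y\neq M_\kb$, then
$\dim Y'>\dim Y$ for large $m$.

Let $(E,\phi)$ be the period datum of the geometric generic anticanonical curve
of a non-isotrivial surface in $Y(\kb)$. The homomorphism $\phi$ is injective,
so all the triples below belong to $Z_m$. Suppose that Eq.~(\ref{eq:stall})
holds. Choose $(E',P,\phi')$ over $(E,\phi)$, a point
$Q\in E'[m]\setminus\langle P\rangle$, and any
$\xi\in\Hom(\Lambda,\langle Q\rangle)$. In the sequence
$$
(E',P,\phi')\,,\quad(E',Q,\phi')\,,\quad(E',Q,\phi'+\xi)\,,\quad
(E',P,\phi'+\xi)
$$
consecutive terms have the same image under $\sigma$, $\tau$ and $\sigma$,
respectively. The first term lies in the set (\ref{eq:stall}), so the last one
does too. This says that $\nu_E(\phi+\psi\xi)\in Y$.

Hence $\nu_E^{-1}(Y)$ contains $\phi+\Hom(\Lambda,\langle\psi Q\rangle)$. Since
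$\nu_E$ is dominant, Lemma \ref{l:dense} excludes this for large $m$.
\end{proof}

\subsection{Irreducibility of the generic fibre}

We now lengthen the chains until the generic fibre of $e$ becomes geometrically
irreducible. Following the Stein factorization along chains is an idea used by
Koll\'ar for rational curves \cite{Ko1}.

Let $N$ be a connected finite \'etale cover of a dense open subset of $M_\kb$.
Let $\Omega$ be an algebraic closure of $\kb(j)$ and $E$ an elliptic curve over
$\Omega$ whose invariant is transcendental over $\kb$. We denote by
$B_E(N)\subset A_E$ the union of the prime divisors along which $\nu_E^\ast N$
is ramified.

\begin{lemma}
If $j(E)=j$ and $B_E(N)$ is empty, then $N$ has degree one.
\label{l:sc}
\end{lemma}
\begin{proof}
We work over $\kb$. Let $\Uc\subset(\Ps^2)^8$ be the open set of tuples such
that the cubics through them form a pencil on which $j$ is not constant. We
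first show that its complement has codimension at least two.

The base locus of the map $j\colon\Ps^9\dashrightarrow\Ps^1$ is the closure
$\Sigma$ of the set of cuspidal cubics, which is irreducible of dimension $7$.
Every plane of $\Ps^9$ meets $\Sigma$, and $j$ is not constant on a line that
misses $\Sigma$. So every tuple outside $\Uc$ lies on a member of $\Sigma$.

The variety of tuples together with a member of $\Sigma$ through them is flat
over $\Sigma$, with irreducible generic fibre. Hence it is irreducible, of
dimension $15$. Its image in $(\Ps^2)^8$ meets $\Uc$, by the example at the end
of Subsection \ref{ss:prelim}. Thus the complement of $\Uc$ has dimension at
most $14$.

The map $(\Ps^2)^8\dashrightarrow M$ has geometrically integral generic fibre,
so the pull-back $N_1$ of $N$ is connected. Suppose that its degree is greater
than one. Since $(\Ps^2)^8$ is simply connected, by purity $N_1$ is ramified
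along some prime divisor $B$, and $B$ meets $\Uc$.

Let $\Qc\to\Uc$ be the smooth morphism whose fibres are the sets of smooth
cubics through the tuples. The function $j$ is not constant on the preimage of
$B$. Over $\Qc$ we have the Jacobian of the universal cubic, and a homomorphism
from $\Lambda$ to its group of sections. It is obtained by sending $h$ to
$\Oc(1)$ and $e_i$ to the $i$-th point.

On the other hand, by purity $\nu_E^\ast N$ extends to a finite \'etale cover of
$A_E$. Finite \'etale covers descend through purely inseparable extensions of
the ground field. So there is a curve $C$, \'etale over the $j$-line minus
$\{0,1728\}$, and a model $\Ec\to C$ of $E$, such that the pull-back of $N$
extends to a finite \'etale cover of the abelian scheme $\Hom(\Lambda,\Ec)$.

Let $\Qc'$ be the scheme of isomorphisms between the Jacobian of the universal
cubic and $\Ec$ over the fibre product of $\Qc$ and $C$ over the $j$-line. It is
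an \'etale double cover of this fibre product. Thus $\Qc'\to(\Ps^2)^8$ is
smooth, and its image contains the generic point of $B$. There is a morphism
$\Qc'\to\Hom(\Lambda,\Ec)$ compatible with the rational maps to $M$. Hence the
pull-back of $N_1$ to $\Qc'$ is unramified everywhere. By smoothness, $N_1$ is
unramified along $B$, a contradiction.
\end{proof}

\begin{prop}
There is a family of covers of $S$ for which $e$ is dominant and has
geometrically irreducible generic fibre.
\label{p:stein}
\end{prop}
\begin{proof}
For a family with $e$ dominant, let $n(T)$ be the degree of the separable
closure of $\kb(M)$ in $\kb(T)$. We want $n(T)=1$. By Proposition \ref{p:dom} it
suffices to show that if $n(T)>1$, then $n(T[m])<n(T)$ for large $m$.

Let $N$ and $N'$ be the covers defined by these separable closures for $T$ and
$T[m]$. By Lemma \ref{l:irr}, the covers $\tau^\ast N$ and $\sigma^\ast N'$ of
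dense open subsets of $Z_m$ are irreducible. The map $T\dashrightarrow N$ has
geometrically irreducible generic fibre, and so has its base change
$T[m]\dashrightarrow\tau^\ast N$. Thus $\kb(\tau^\ast N)$ is the separable
closure of $\kb(Z_m)$ in $\kb(T[m])$, and it contains $\kb(\sigma^\ast N')$. It
follows that $n(T[m])\le n(T)$, and that equality implies
$\sigma^\ast N'\simeq\tau^\ast N$ over the generic point of $Z_m$.

Assume equality. Fix $E$ over $\Omega$ with invariant $j$, and an isogeny
$\psi\colon E'\to E$ with kernel $\langle P\rangle$ of order $m$. Let $Q$ be any
point of order $m$ of $E'$. Since $j(E')$ is transcendental, the map
$\phi'\mapsto(E',Q,\phi')$ takes the generic point of $A_{E'}$ to the generic
point of the nine-dimensional variety $(Z_m)_\kb$. Hence $\nu_{E'}^\ast N'$ is
the pull-back of $\nu^\ast_{E'/\langle Q\rangle}N$ by the \'etale isogeny
$A_{E'}\to A_{E'/\langle Q\rangle}$.

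Taking $Q=P$, we see that $B_{E'}(N')$ is the preimage of $B_E(N)$. Taking
$Q\notin\langle P\rangle$, we see that it is invariant under translation by
$\Hom(\Lambda,\langle Q\rangle)$. Therefore $B_E(N)$ is invariant under
$\Hom(\Lambda,\langle\psi Q\rangle)$. But $B_E(N)$ does not depend on $m$, and
it is not empty by Lemma \ref{l:sc}. Lemma \ref{l:dense} now bounds $m$.
\end{proof}

\subsection{Cuspidal covers and surfaces over finite fields}

Let us call a del Pezzo surface of degree one over $K$ \emph{cuspidal} if it is
not isotrivial and has a cuspidal anticanonical curve defined over $K$.

\begin{thm}
Let $S$ be a del Pezzo surface of degree one over a perfect field $k$ of
characteristic different from $2$. There is a geometrically integral $k$-variety
$T^\ast$ such that, for every perfect field $K\supseteq k$ with
$T^\ast(K)\neq\emptyset$, some cuspidal surface dominates $S_K$ over $K$.
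\label{th:chain}
\end{thm}
\begin{proof}
Let $V$ be the twist of $\Hom(\Lambda,\Ga)$ by the Galois action. Let
$V^\circ\subset V$ be the nonempty open set of period data whose surface is not
isotrivial. The fibres of $V^\circ\to M$ are finite unions of orbits of the
scalars. So the closure $\Dc\subset M_\kb$ of the image is a prime divisor.

For $m\ge13$ the scheme $W_m=V^\circ\times_{M,\sigma}Z_m$ is geometrically
integral by Lemma \ref{l:irr}. Its image in $Z_m$ is dense in
$\sigma^{-1}(\Dc)$, which is irreducible of dimension $8$. We claim that
$\tau\colon W_m\to M$ is dominant for large $m$.

If it is not, let $Y$ be the closure of the image. The generic member of $Y$ is
not isotrivial, so $\tau^{-1}(Y)$ is irreducible of dimension at most $8$. It
must then be equal to $\sigma^{-1}(\Dc)$. Let $(E',\phi')$ be the period datum
of the geometric generic anticanonical curve of a fixed non-isotrivial surface
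in $\Dc$, and let $P\in E'$ have order $m$. The triples $(E',P,\phi'+\xi)$, with
$\xi\in\Hom(\Lambda,\langle P\rangle)$, all have the same image under $\tau$.
Hence $\nu_{E'}^{-1}(\Dc)$ contains $\phi'+\Hom(\Lambda,\langle P\rangle)$, and
Lemma \ref{l:dense} bounds $m$. This proves the claim.

Fix such an $m$, take $(T,e)$ as in Proposition \ref{p:stein}, and form
$T\times_{M,\tau}W_m$. Its generic fibre over $W_m$ is geometrically
irreducible. So over $\kb$ it has exactly one irreducible component which
dominates $W_m$. This component is stable under the Galois group, and with its
reduced structure it descends to a $k$-variety $T^\ast$.

A $K$-point of $T^\ast$ gives $t\in T(K)$ and $z\in Z_m(K)$ such that
$\tau(z)=e(t)$ and $\sigma(z)$ is cuspidal. Then $\sigma(z)$ dominates $e(t)$,
which dominates $S_K$.
\end{proof}

\begin{thm}
There is a constant $q_0$ such that every del Pezzo surface of degree one over a
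finite field $\FF_q$, with $q$ odd and $q\ge q_0$, is unirational over $\FF_q$.
\label{th:main}
\end{thm}
\begin{proof}
Otherwise there are odd prime powers $q_i\to\infty$ and del Pezzo surfaces $S_i$
of degree one over $\FF_{q_i}$ which are not unirational. Let $k$ be a
nonprincipal ultraproduct of the fields $\FF_{q_i}$. It is a perfect field of
characteristic different from $2$, possibly zero. By the Lang--Weil estimates,
every geometrically integral $k$-variety has a rational point \cite{Ax}.

The coefficients of the equations (\ref{eq:w}) of the $S_i$ define a surface $S$
over $k$. It is smooth by \L o\'s's theorem, so it is a del Pezzo surface of
degree one. By Theorem \ref{th:chain} there is a cuspidal surface $S'$ over $k$
and a dominant rational map $S'\dashrightarrow S$ over $k$. Let $d$ bound the
degrees of the polynomials which define this map.

The existence of such an $S'$, and of such a map with the bound $d$, is a first
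order property of the coefficients of $S$. Indeed, smoothness, nonconstancy of
$j$, the presence of a cusp over a given point of $\Ps^1$, and dominance are all
constructible conditions on finitely many coefficients. By \L o\'s's theorem
again, some $S_i$ is dominated over $\FF_{q_i}$ by a cuspidal surface. That
surface is unirational by Theorem \ref{th:cusp}, and so is $S_i$, a
contradiction.
\end{proof}

Together with the results in degree $d\ge2$ quoted in the introduction, this
gives:

\begin{corol}
Only finitely many del Pezzo surfaces over finite fields of odd order can fail
to be unirational. For all but finitely many primes $p$, every del Pezzo surface
over every finite field of characteristic $p$ is unirational.
\qed
\end{corol}

\end{document}
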